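\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\title[Blow-up for the incompressible Vlasov/Navier-Stokes equations]{Finite-time blow-up for the unforced incompressible Vlasov/Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sprays, blow-up, kinetic-fluid equations, drag force, moment problem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
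\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sm}{\mathsf m}
\newcommand{\be}{\mathbf e}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that classical solutions of the incompressible Vlasov/Navier-Stokes equations on the three-dimensional torus can break down in finite time without any external force. The fluid may start from rest. The initial particle distribution is nonnegative, smooth, rapidly decreasing in velocity, and of arbitrarily small mass. The fluid velocity becomes unbounded at a Type II rate, while the distribution function stays smooth. The main step is a realization theorem for the linear Vlasov equation with friction. In a given odd velocity field, which may have point singularities obeying suitable power bounds, every odd smooth force vanishing to infinite order at the singular points is, on a short time interval and up to a gradient, exactly the drag force of a nonnegative particle distribution. We apply this theorem to the forced Navier-Stokes singularity constructed by OpenAI, whose properties we quote.
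\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A spray consists of a large number of small particles carried by a fluid. In the description going back to Williams \cite{Will} and O'Rourke \cite{Rou}, the particles are represented by a distribution function $f(t,x,v)\ge0$, and the two phases exchange momentum through friction. For a thin spray in a viscous incompressible fluid with velocity $u(t,x)$ and pressure $p(t,x)$, this leads to the Vlasov/Navier-Stokes equations
\begin{equation}\label{vns}
\begin{aligned}
&\pa_t f+v\cdot\nabla_x f+\nabla_v\cdot((u-v)f)=0,\qquad (x,v)\in\T^3\times\R^3,\\
&\pa_t u+u\cdot\nabla_x u-\mu\Delta_x u+\nabla_x p=\int_{\R^3}(v-u)f\,dv,\qquad \nabla_x\cdot u=0,
\end{aligned}
\end{equation}
with initial data
\begin{equation}\label{ini}
(f,u)|_{t=0}=(f_0,u_0).
\end{equation}
Here $\T^3=(\R/2\pi\Z)^3$ and $\mu>0$ is the viscosity. The system is closed: no external force acts on it, and its total energy decreases.

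Much is known about existence. Global weak solutions were constructed for the Stokes version in \cite{Ham} and for \eqref{vns} in \cite{BDGM}. In two dimensions they are unique for suitably decaying data \cite{HMMM}. In three dimensions, global regularity and large-time behavior are understood under smallness assumptions \cite{CK,HMM,HK,Dan,BEH}. Nonuniqueness in classes of weak solutions for which no energy inequality is required was recently obtained in \cite{Li}.

Singularities are far less understood. Their study for kinetic-fluid systems was initiated by Choi \cite{Choi}, who extended the virial arguments of Sideris \cite{Sid} and Xin \cite{Xin} to a Vlasov equation coupled with a compressible fluid. His criteria exclude global classical solutions when certain integrals of the data satisfy an inequality. They rely on the pressure law, so they do not apply to \eqref{vns}, and they do not describe the breakdown. For a compressible fluid alone, smooth imploding solutions were later constructed in \cite{MRRS}.

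For an incompressible fluid alone, OpenAI \cite{OAI} has constructed a solution of the Navier-Stokes equations which starts from rest and blows up under a smooth \emph{external force}. Lei and Ren gave an exposition \cite{LR1,LR2} and a simplified proof \cite{LR3}; forced singularities for the Euler equations had been constructed earlier in \cite{CM}. The force is essential in that construction: it cannot even vanish near the singular point \cite{CIV}. An unforced Type I singularity has since been announced by Alp\"oge and Buckmaster, as reported in \cite[Section 1.3]{LR3}. That result concerns the case $f\equiv0$, and we do not use it. To our knowledge, no singular solution of \eqref{vns} arising from smooth data with $f_0\not\equiv0$ has been constructed. In particular, it was not known whether the particles can create a singularity in a fluid that would be smooth without them.

We show that they can, even if the fluid is initially at rest and the particles have arbitrarily small total mass (Theorem \ref{thm1}). The idea is to let the particles exert the force of \cite{OAI}. Once the velocity field $U$ is prescribed, the Vlasov equation is linear, and we look for a solution such that
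\begin{equation}\label{goal}
f\ge0,\qquad \int_{\R^3}(v-U)f\,dv=F+\nabla_x\pi
\end{equation}
for a given $F$. There are three difficulties. The identity must be exact, since no stability of the singular flow is available. The function $f$ must be nonnegative. Finally, the particles move in the singular field $U$ itself, and yet must produce a smooth force. Theorem \ref{thm2} solves \eqref{goal} for a general class of pairs $(U,F)$.

The proof has two parts. We first match the Taylor series of $F$ at the singular time by solving a moment problem with a positivity constraint. The remainder is decomposed into plane waves, localized at a distance $\tau$ from the singular time. Each wave is produced, up to a relative error of size $\tau^\kappa$, by two fast and dilute beams travelling in opposite directions. The beams sweep the whole torus while the wave is active, but leave the support of $U$ before the singular time. An iteration with nonnegative coefficients removes the errors.

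Some ingredients have antecedents. Distribution functions with prescribed moments are used to generate fields in the control theory of kinetic equations \cite{Gla,GHK}, and Moyano \cite{Moy} used the drag force to steer the fluid in the two-dimensional version of \eqref{vns}. In those works a source term acts in the kinetic equation, whereas here only $f_0$ can be chosen. Straightening characteristics by a change of the velocity variable is a known device; see \cite{BD,HKR}. Adjusting high moments by small masses placed far away is classical in moment problems; compare \cite{Boas}.

Section \ref{sec2} contains the basic estimates and the statements of the results. Section \ref{sec3} solves \eqref{goal}. In Section \ref{sec4} we state the properties of the forced singularity that we need, and deduce the blow-up. An elementary divergence equation is treated in Appendix \ref{app}.

\section{Preliminaries and main results}\label{sec2}

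\subsection{A priori estimates}
We write $\la z\ra=1+|z|$ and regard the unit ball $B_1$ as a subset of $\T^3$. Let $\cS$ be the Fr\'echet space of smooth functions on $\T^3\times\R^3$ for which all the norms
\[
|h|_n:=\max_{|\alpha|\le n}\sup_{x,v}\la v\ra^n|\pa^\alpha_{x,v}h|
\]
are finite, and set $\|h\|_{1,\infty}:=\|h\|_{L^1}+\|h\|_{L^\infty}$. A vector field is \emph{odd} if $U(-x)=-U(x)$, and a distribution function is \emph{even} if $h(-x,-v)=h(x,v)$. A smooth function is \emph{flat} on a set if it vanishes there with all its derivatives. We denote by $\PP$ the orthogonal projection onto divergence-free fields of mean zero. An odd field annihilated by $\PP$ is a gradient.

\begin{definition}
A \emph{classical solution} of \eqref{vns} on a time interval $I$ is a solution with $0\le f\in C^\infty(I;\cS)$ and $u,p\in C^\infty(I\times\T^3)$.
\end{definition}

Classical solutions conserve the particle mass and satisfy
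\[
\frac12\frac{d}{dt}\Big(\int|u|^2dx+\iint|v|^2f\,dxdv\Big)+\mu\int|\nabla_xu|^2dx+\iint|u-v|^2f\,dxdv=0 .
\]

\begin{lemma}\label{lem:uniq}
Two classical solutions with the same initial data have the same $f$ and $u$ on their common interval of existence.
\end{lemma}
\begin{proof}
The differences $\bar f=f_1-f_2$ and $\bar u=u_1-u_2$ satisfy
\[
\pa_t\bar f+v\cdot\nabla_x\bar f+\nabla_v\cdot((u_2-v)\bar f)=-\bar u\cdot\nabla_vf_1 .
\]
The difference of the drag forces is $\int(v-u_2)\bar f\,dv-\bar u\int f_1\,dv$. Since $\la v\ra^{-2}\in L^2(\R^3)$, its $L^2$ norm is at most $C\|\la v\ra^3\bar f\|_{L^2}+C\|\bar u\|_{L^2}$. The $L^2$ estimates for the two equations show that $y=\|\la v\ra^3\bar f\|_{L^2}^2+\|\bar u\|_{L^2}^2$ satisfies $y'\le Cy$ on compact time intervals.
\end{proof}

Consider now the Vlasov equation in a given field $U$, for $t<T$:
\begin{equation}\label{vlU}
\pa_t f+v\cdot\nabla_x f+\nabla_v\cdot((U-v)f)=0 .
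\end{equation}
We reverse time and remove the friction by setting
\begin{equation}\label{change}
s=e^{T-t}-1,\qquad w=-\frac{v}{1+s},\qquad g(s,x,w)=(1+s)^3f(t,x,v),\qquad E(s,x)=\frac{U(t,x)}{(1+s)^2}.
\end{equation}
The time $T$ corresponds to $s=0$. Equation \eqref{vlU} becomes
\begin{equation}\label{vl}
\pa_sg+w\cdot\nabla_xg+E\cdot\nabla_wg=0,
\end{equation}
and the drag force is
\begin{equation}\label{drag}
\int_{\R^3}(v-U)f\,dv=-(1+s)\cB[g],\qquad \cB[g]:=\int_{\R^3}\big(w+(1+s)E\big)g\,dw .
\end{equation}
Let $\Phi_{r,s}(x,w)$ be the state at time $r$ of the characteristic $X''=E(r,X)$ whose state $(X,X')$ at time $s$ is $(x,w)$. These maps preserve Lebesgue measure.

\begin{lemma}\label{lem:tr}
Let $0<a<1$ and suppose that, for all $j$ and $\alpha$,
\begin{equation}\label{Ebd}
|\pa_s^j\pa_x^\alpha E|\le C_{j,\alpha}\,s^{-a(1+2j+|\alpha|)},\qquad 0<s\le1 .
\end{equation}
Then for every $n$ there are $C_n,N_n$ such that $|h\circ\Phi_{r,s}|_n\le C_n\tau^{-N_n}|h|_n$ whenever $r,s\in[\tau,1]$.
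\end{lemma}
\begin{proof}
Since $\int_0^1\|E\|_{L^\infty}ds<\infty$, the velocity changes by a bounded amount along a characteristic. If $y''=\nabla_xE\,y+\phi$, the bound $|\nabla_xE|\le Cs^{-2}$ shows that $Q=|y|+s|y'|$ satisfies $|Q'|\le CQ/s+|\phi|$. The Gronwall factor on $[\tau,1]$ is therefore at most $\tau^{-C}$. Each derivative of $X$ with respect to $(x,w)$ solves such an equation, where $\phi$ is a polynomial in lower derivatives of $X$ and derivatives of $E$. By induction, each derivative of $\Phi_{r,s}$ is bounded by a power of $1/\tau$.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm1}
There is $b\in(\frac12,\frac{51}{100})$ with the following property. Let $\mu>0$, and let $u_0\in C^\infty(\T^3)$ be odd and divergence free, for instance $u_0=0$. For every sufficiently small $T>0$ and every $\eps>0$ there exists
\[
f_0\in\cS,\qquad f_0\ge0,\qquad \|f_0\|_{L^1}+\|f_0\|_{L^\infty}\le\eps,
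\]
such that \eqref{vns}-\eqref{ini} has a unique classical solution on $[0,T)$, and
\[
\|u(t)\|_{L^\infty}\ge c\,(T-t)^{-b}\qquad\mbox{for $t$ close to $T$},
\]
with $c>0$. In particular, the life-span of the solution is exactly $T$. The velocity extends smoothly to $t=T$ away from two points. The distribution function belongs to $C^\infty([0,T];\cS)$, and the drag force belongs to $C^\infty([0,T]\times\T^3)$.
\end{theorem}

To state the result behind this theorem, fix $a\in[\frac12,\frac59)$ and a sequence $K=(K_n)_{n\ge0}$ of positive numbers. Let $\Sigma=-\Sigma$ be a nonempty finite subset of $B_1$. We consider odd vector fields
\[
U\in C^\infty([T-1,T)\times\T^3),\qquad F\in C^\infty([T-1,T]\times\T^3),
\]
subject to the following conditions.
\begin{itemize}
\item[{\bf (H1)}] For all $j$ and $\alpha$, $|\pa_t^j\pa_x^\alpha U|\le K_{j+|\alpha|}(T-t)^{-a(1+2j+|\alpha|)}$. For $t\ge T/2$, the field $U(t)$ is supported in $B_1$.
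\item[{\bf (H2)}] For all $j$ and $\alpha$ there are $C,N$ such that $|\pa_t^j\pa_x^\alpha U|\le C\operatorname{dist}(x,\Sigma)^{-N}$.
\item[{\bf (H3)}] $F$ is flat on $\{T\}\times\Sigma$.
\end{itemize}
No equation relating $U$ and $F$ is assumed.

\begin{theorem}\label{thm2}
There is $T_0=T_0(a,K)\in(0,1)$ with the following property. If $0<T\le T_0$ and {\bf (H1)}-{\bf (H3)} hold, then for every $\eps>0$ there is a nonnegative $f\in C^\infty([0,T];\cS)$ with $\|f(0)\|_{1,\infty}\le\eps$ which solves \eqref{vlU} on $[0,T)$ and satisfies
\[
\int_{\R^3}(v-U)f\,dv=F+\nabla_x\pi\qquad\mbox{for some }\pi\in C^\infty([0,T]\times\T^3).
\]
\end{theorem}

Theorem \ref{thm2} has content for smooth fields as well. It shows that, locally in time and within the odd class, \eqref{vns} places no restriction on the fluid velocity other than incompressibility.

\begin{corollary}\label{cor}
Let $U\in C^\infty([0,1]\times\T^3)$ be odd and divergence free. There is $T_1>0$ such that, for every $\eps>0$, the system \eqref{vns} has a classical solution on $[0,T_1]$ with $u=U$ and $\|f(0)\|_{1,\infty}\le\eps$.
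\end{corollary}

\begin{remark}
The proofs of Theorem \ref{thm2} and Corollary \ref{cor} are self-contained. Theorem \ref{thm1} also uses the forced singularity of \cite{OAI}, through the properties listed in Theorem \ref{thm:forced}.
\end{remark}

\begin{remark}
The particles are few but fast. Their kinetic energy is finite and is not claimed to be small, so there is no conflict with the small-data theory. Oddness serves only to make the spatial mean of the drag force vanish. We do not obtain data compactly supported in $v$, and we make no claim about stability or about the problem in $\R^3$.
\end{remark}

\section{Prescribing the drag force}\label{sec3}

In this section we prove Theorem \ref{thm2}. We use the variables \eqref{change} and set
\[
S:=e^T-1,\qquad G(s,x):=-\frac{F(t,x)}{1+s}.
\]
We may assume $S\le1/2$. By {\bf (H1)}, the field $E$ satisfies \eqref{Ebd} with constants depending only on $a$ and $K$, and
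\begin{equation}\label{Esupp}
\operatorname{supp}E(s)\subset B_1\qquad\mbox{for }0<s\le S/4 .
\end{equation}
By \eqref{drag}, we need an even nonnegative solution of \eqref{vl} with $\PP\cB[g]=\PP G$ on $(0,S]$.

\subsection{The Taylor series at the singular time}\label{sec:taylor}

\begin{proposition}\label{prop:taylor}
For every $\eps>0$ there is a nonnegative $g\in C^\infty([0,1];\cS)$ solving \eqref{vl} for $s>0$, such that $\|g(0)\|_{1,\infty}\le\eps$, the field $\cB[g]$ is smooth up to $s=0$, and $\PP(G-\cB[g])$ is flat on $\{s=0\}$.
\end{proposition}

Let $\Omega=\T^3\setminus\Sigma$. Fix a smooth even function $d:\Omega\to(0,\frac12]$ equal to $\operatorname{dist}(\cdot,\Sigma)$ near $\Sigma$. We call a function in $C^\infty(\Omega)$ \emph{moderate} if each of its derivatives is bounded by a constant times a power of $1/d$. By {\bf (H2)}, $E$ extends smoothly to $[0,1]\times\Omega$, and its Taylor coefficients $E_n(x)$ at $s=0$ are moderate. By {\bf (H3)}, the Taylor coefficients $G_n(x)$ of $G$ are flat on $\Sigma$.

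We need a single flat weight which dominates all the $G_n$. Choose numbers $y_n$, $n\ge1$, with $y_{n+1}\ge y_n+1$, such that $|\pa^\alpha G_j|\le d^n$ whenever $j+|\alpha|\le n$ and $d\le e^{-y_n}$. Let $\lambda$ be a smooth nondecreasing function, with bounded derivatives of each positive order, such that $\lambda=0$ on $(-\infty,y_1]$ and $n-1\le\lambda\le n$ on $[y_n,y_{n+1}]$. Set
\[
\varpi:=d^{\lambda(-\log d)} .
\]
For every $N$, the quantity $d^{-N}\varpi$ is an increasing function of $d$ for small $d$, and tends to zero with $d$. Let $\cA$ be the space of $h\in C^\infty(\Omega)$ such that, for every $\alpha$,
\[
|\pa^\alpha h|\le Cd^{-N}\varpi\qquad\mbox{for some }C,N .
\]
This space contains $\varpi$ and the components of every $G_n$. It is stable under differentiation and under multiplication by moderate functions. Its elements extend to smooth functions on $\T^3$ that are flat on $\Sigma$. We also use the Fr\'echet space $\cF\subset\cS$ defined by the norms
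\[
[h]_n:=\max_{|\alpha|\le n}\sup_{x,w}d^{-n}\la w\ra^n|\pa_{x,w}^\alpha h| .
\]
The \emph{moments} of order $j$ of $h$ are the functions $\int w^\gamma h\,dw$ with $|\gamma|=j$. Fix a radial $\theta\in C_c^\infty(\R^3)$ with $\theta\ge0$ and $\theta=1$ on the unit ball.

\begin{lemma}\label{lem:mom}
Let $n\ge0$ and $\eps>0$, and let $H\in\cA^3$ be odd. There is an even $\psi\in\cF$, all of whose moments lie in $\cA$, such that its moments of order at most $n$ vanish and
\[
\PP\int_{\R^3}w\,(w\cdot\nabla_x)^n\psi\,dw=\PP H,\qquad \psi\ge-\eps\varpi\mathbf 1_{|w|\le1},\qquad [\psi]_n+\|\psi\|_{L^1}\le\eps .
\]
\end{lemma}
\begin{proof}
Lemma \ref{lem:div} gives functions $M_\gamma\in\cA$, $|\gamma|=n+1$, such that $\int w(w\cdot\nabla_x)^nh\,dw=H$ whenever $h$ has these moments of order $n+1$. Choose $\theta_\gamma\in C_c^\infty(\{|w|<1\})$ such that $\int w^{\gamma'}\theta_\gamma\,dw=\delta_{\gamma\gamma'}$ for $|\gamma|,|\gamma'|\le n+1$. Choose $C$ and $N\ge0$ such that
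\[
Q:=Cd^{-N}\varpi\ge\sum_{|\gamma|=n+1}|M_\gamma|\,\|\theta_\gamma\|_{L^\infty}.
\]
For a large constant $\Lambda_0$, let $\Lambda=\Lambda_0d^{-N}$ and $\psi=\psi'-\psi''$, where
\begin{align*}
\psi'&=\Lambda^{-n-4}\Big(Q\,\theta(w/\Lambda)+\sum_{|\gamma|=n+1}M_\gamma\,\theta_\gamma(w/\Lambda)\Big),\\
\psi''&=Q\sum_{|\gamma|\le n}\Lambda^{|\gamma|-n-1}\Big(\int z^\gamma\theta(z)\,dz\Big)\theta_\gamma(w).
\end{align*}
Then $\psi\in\cF$, its moments lie in $\cA$, and those of order at most $n$ vanish. Its moments of order $n+1$ are $M_\gamma+Q\int w^\gamma\theta\,dw$. The second term contributes $\int w(w\cdot\nabla_x)^nQ\,\theta(w)\,dw$. This is a gradient, because $\int w(w\cdot k)^n\theta\,dw$ is parallel to $k$.

We have $\psi'\ge0$ and $|\psi''|\le C\Lambda_0^{-1}\varpi\mathbf 1_{|w|\le1}$. On the support of $\psi'$ we have $\la w\ra\le C\Lambda$, and differentiation costs only powers of $1/d$, uniformly in $\Lambda_0$. These powers are absorbed by $\varpi$, so $[\psi]_n+\|\psi\|_{L^1}\le C/\Lambda_0$. Take $\Lambda_0$ large and replace $\psi$ by its even part. Since $H$ is odd, all the properties are preserved.
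\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:taylor}]
Given $g_0\in\cF$, the formal solution $\sum g_ns^n$ of \eqref{vl} is determined by
\[
(n+1)g_{n+1}=-w\cdot\nabla_xg_n-\sum_{j=0}^nE_j\cdot\nabla_wg_{n-j}.
\]
Thus $g_n\in\cF$. By induction, $g_n-\frac{(-1)^n}{n!}(w\cdot\nabla_x)^ng_0$ is a finite sum of terms $c(x)w^\gamma\pa^\alpha_{x,w}g_0$, with $c$ moderate and $|\gamma|\le n-1$. After integration by parts in $w$, the coefficient of $s^n$ in the formal series of $\cB[g]$ takes the form
\[
\cB_n[g_0]=\frac{(-1)^n}{n!}\int_{\R^3}w\,(w\cdot\nabla_x)^ng_0\,dw+\mathcal L_n[g_0],
\]
where $\mathcal L_n$ is a linear differential operator, with moderate coefficients, acting on the moments of $g_0$ of order at most $n$. If $g_0$ is even, then $\cB_n[g_0]$ is odd.

Let $\psi_{-1}=\eps\varpi\theta$. For $n\ge0$, define $\psi_n$ by Lemma \ref{lem:mom}, with $2^{-n-1}\eps$ in place of $\eps$ and
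\[
H=(-1)^nn!\,\big(G_n-\cB_n[\psi_{-1}+\dots+\psi_{n-1}]\big).
\]
The series $g_0=\sum_{n\ge-1}\psi_n$ converges in $\cF$. Its sum is nonnegative, and $\|g_0\|_{1,\infty}\le C\eps$. Since $\cB_n[\psi_j]=0$ for $j>n$, we have $\PP\cB_n[g_0]=\PP G_n$ for all $n$.

It remains to pass to an actual solution. Borel's lemma gives $\tilde g\in C^\infty([0,1];\cF)$ with Taylor coefficients $g_n$. By {\bf (H2)}, multiplication by $E$ preserves $C^\infty([0,1];\cF)$. Hence $\cB[\tilde g]$ is smooth, with Taylor coefficients $\cB_n[g_0]$, and the residual $\mathcal R=(\pa_s+w\cdot\nabla_x+E\cdot\nabla_w)\tilde g$ is flat at $s=0$ as an $\cS$-valued function. Put
\[
g(s)=\tilde g(s)-\int_0^s\mathcal R(r)\circ\Phi_{r,s}\,dr .
\]
By Lemma \ref{lem:tr}, the integral is $O(s^n)$ in $\cS$ for every $n$. Its time derivatives have the same property, by the transport equation it solves and \eqref{Ebd}. Thus $g\in C^\infty([0,1];\cS)$ solves \eqref{vl}, and $\cB[g]-\cB[\tilde g]$ is flat at $s=0$. Finally, $\inf g(s)$ is constant for $s>0$ and continuous at $s=0$, so $g\ge0$.
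\end{proof}

\subsection{Forces that are flat in time}

\begin{proposition}\label{prop:flat}
There is $S_0=S_0(a,K)>0$ with the following property. Let $S\le S_0$, and let $H\in C^\infty([0,1]\times\T^3;\R^3)$ be flat on $\{s=0\}$. For every $\eps>0$ there is a nonnegative $g\in C^\infty([0,S];\cS)$ solving \eqref{vl} for $s>0$, such that $\|g(0)\|_{1,\infty}\le\eps$, the field $\cB[g]$ is smooth up to $s=0$, and $\PP\cB[g]=\PP H$ on $[0,S]$.
\end{proposition}

Fix $\vartheta\in C^\infty(\R)$, positive on $(\frac12,2)$ and zero elsewhere, with $\sum_{n\in\Z}\vartheta(2^ns)^2=1$ for $s>0$. We use scales $\tau\in\{2^{-n}S:n\ge0\}$ and frequencies $\zeta=(\omega,k)\in\tau^{-1}\Z\times\Z^3$. Expand a field $H$ on $(0,2S)\times\T^3$ in Fourier series of time period $2\pi\tau$:
\[
\vartheta(s/\tau)H(s,x)=\sum_\zeta\widehat H_\tau(\zeta)e^{i(\omega s+k\cdot x)},\qquad 0<s<2\pi\tau .
\]
Define
\[
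W_{M,m}(\tau,\zeta):=\tau^{-M}\la\tau^ak\ra\la\zeta\ra^m,\qquad \|H\|_{M,m}:=\sum_{\tau,\zeta}W_{M,m}(\tau,\zeta)|\widehat H_\tau(\zeta)| .
\]
For $M,m\ge0$, convergence in this norm implies locally uniform convergence on $(0,2S)\times\T^3$. All these norms are finite if $H$ is smooth on $[0,2S]\times\T^3$ and flat at $s=0$.

For each $k\ne0$, select an index $i$ with $|k_i|=\max_j|k_j|$. The two vectors $e_j-(k_j/k_i)e_i$, $j\ne i$, form a basis of $k^\perp$. A \emph{label} $\nu=(\tau,\zeta,c,\be)$ consists of a scale, a frequency with $k\neq0$, a complex number $c$ with $c^4=1$, and one of these two vectors $\be$. Set
\[
\phi_\nu(s,x):=\vartheta(s/\tau)\re\big(ce^{i(\omega s+k\cdot x)}\big)\,\be .
\]
Every complex number is a nonnegative combination of the four values of $c$. Since $\sum_\tau\vartheta(s/\tau)^2=1$ on $(0,S]$, every real $H$ with $\|H\|_{0,0}<\infty$ therefore has a decomposition
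\begin{equation}\label{dec}
\PP H=\sum_\nu\lambda_\nu\phi_\nu\quad\mbox{on }(0,S],\qquad\lambda_\nu\ge0,\qquad\sum_\nu\lambda_\nu W_{M,m}(\nu)\le2\|H\|_{M,m},
\end{equation}
where the same coefficients serve for all $M$ and $m$. Put
\[
\kappa:=\frac{5-9a}{6}\in\Big(0,\frac1{12}\Big].
\]

\begin{lemma}\label{lem:beam}
Let $S$ be sufficiently small, depending on $a$ and $K$. For each $V_0\ge1$ and each label $\nu$, there are a nonnegative solution $g_\nu\in C^\infty([0,2S];\cS)$ of \eqref{vl} and a real field $\cE_\nu$ such that
\[
\PP\cB[g_\nu]=\phi_\nu+\PP\cE_\nu
\]
and
\begin{align}
\|\cE_\nu\|_{M,0}&\le C_M\tau^\kappa W_{M,0}(\nu)&&\mbox{for }M\ge M_0,\label{err1}\\
\|\cE_\nu\|_{M_0,m}&\le C_*\tau^\kappa W_{M_0,m}(\nu)+C_m'W_{M_m,0}(\nu)&&\mbox{for }m\ge1.\label{err2}
\end{align}
Moreover, $\|g_\nu(0)\|_{1,\infty}\le C\la\zeta\ra/V_0$. Each seminorm of $g_\nu$ in $C^\infty([0,2S];\cS)$, and of $\cB[g_\nu]$ in $C^\infty([0,2S]\times\T^3)$, is bounded by a constant times a power of $V_0\la\zeta\ra/\tau$. The constants and the exponents, including $M_m\ge M_0\ge 0$, are independent of $\nu$, $S$ and $V_0$. The constant $C_*$ is also independent of $m$.
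\end{lemma}

We prove this lemma in the next two subsections. We first show that it suffices.

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let $H^0=H$. Given $H^n$, let $\lambda^n_\nu$ be its coefficients in \eqref{dec}, and set $H^{n+1}=-\sum_\nu\lambda_\nu^n\cE_\nu$. Then
\begin{equation}\label{tele}
\sum_\nu\lambda^n_\nu\,\PP\cB[g_\nu]=\PP H^n-\PP H^{n+1}\qquad\mbox{on }(0,S].
\end{equation}
Choose $S_0$ such that $\max\{C_{M_0},C_*\}S_0^\kappa\le\frac14$. For $M>M_0$, by treating small and large $\tau$ separately, we have $C_M\tau^{\kappa-M}\le\frac14\tau^{-M}+C_M''\tau^{-M_0}$. Thus \eqref{dec}-\eqref{err2} give
\begin{align*}
\|H^{n+1}\|_{M_0,0}&\le\tfrac12\|H^n\|_{M_0,0},\\
\|H^{n+1}\|_{M,0}&\le\tfrac12\|H^n\|_{M,0}+2C_M''\|H^n\|_{M_0,0},\\
\|H^{n+1}\|_{M_0,m}&\le\tfrac12\|H^n\|_{M_0,m}+2C_m'\|H^n\|_{M_m,0}.
\end{align*}
Taken in this order, the inequalities show that all these norms are summable in $n$, with bounds independent of $V_0$. Hence $\lambda_\nu:=\sum_n\lambda_\nu^n\ge0$ satisfies, for every $j$,
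\[
\sum_\nu\lambda_\nu\big(\la\zeta\ra/\tau\big)^j\le\sum_\nu\lambda_\nu\big(\la\zeta\ra^{2j}+\tau^{-2j}\big)\le C_j,
\]
with $C_j$ independent of $V_0$. The series $g=\sum\lambda_\nu g_\nu$ therefore converges in $C^\infty([0,S];\cS)$ to a nonnegative solution, and $\cB[g]=\sum\lambda_\nu\cB[g_\nu]$ is smooth. Summing \eqref{tele} gives $\PP\cB[g]=\PP H$. Finally, $\|g(0)\|_{1,\infty}\le C/V_0\le\eps$ if $V_0$ is large.
\end{proof}

\subsection{Estimates for the characteristics}
Fix a scale $\tau$, and set
\[
\ell:=\tau^a,\qquad\delta:=\tau^2/\ell^2,\qquad L:=1+s/\tau .
\]
Note that $\ell^2\le\tau\le\delta\le1$. Let $\eta$ be smooth, with $\eta=0$ on $(-\infty,\frac1{32}]$ and $\eta=1$ on $[\frac1{16},\infty)$. Put $E^\tau=\eta(s/\tau)E$, extended by zero to $s\le0$. This field satisfies \eqref{Ebd} uniformly in $\tau$, and also
\begin{equation}\label{Etau}
|(\ell^2\pa_s)^j(\ell\pa_x)^\alpha E^\tau|\le C_{j,\alpha}/\ell .
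\end{equation}

We consider functions of $(s,s',x,q)\in[0,2S]\times[\tau/2,2\tau]\times\T^3\times\R^3$. Let $\cD$ stand for any of the operators
\[
\ell^2(\pa_s+\pa_{s'}),\qquad\ell\,\pa_{x_j},\qquad(\ell/\tau)\,\pa_{q_j}.
\]
We write $h=\cO(\Gamma)$ if $|\cD^nh|\le C_nL^{N_n}\Gamma$ for all $n\ge0$, where $C_n$ and $N_n$ depend only on $n$, $a$ and $K$. The two times are always differentiated together. This makes the next estimates uniform in $q$, which is essential because the beams will be very fast.

\begin{lemma}\label{lem:char}
Let $S$ be sufficiently small, and consider the equation
\begin{equation}\label{Zeq}
Z''(r)=E^\tau\big(r,x+(r-s)q+Z(r)\big).
\end{equation}
\begin{itemize}
\item[(i)] There is a unique solution with $Z(s')=0$ and $\int_0^1Z'(s'+\lambda(s-s'))\,d\lambda=0$. It satisfies $Z(s)=0$. The functions $z_0:=Z(0)$, $y_0:=Z'(0)$ and $y_1:=Z'(s)$ are smooth, and
\[
z_0,\ \tau y_0,\ \tau y_1=\cO(\delta\ell).
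\]
The map $q\mapsto q+y_1$ is a diffeomorphism of $\R^3$ with positive Jacobian $J=1+\cO(\delta)$.
\item[(ii)] For the solution with $Z(0)=Z'(0)=0$, the function $Y:=Z(s')$ satisfies $Y=\cO(\delta\ell)$.
\end{itemize}
\end{lemma}
\begin{proof}
Work on $I=[0,\max\{s,2\tau\}]$. Under either pair of side conditions,
\[
\sup_I|Z'|\le\int_I|Z''|\,dr,\qquad|Z(r)|\le64\,r\sup_I|Z'|\quad\mbox{for }r\ge\tau/32 .
\]
For small $S$ we have
\begin{equation}\label{contr}
64\int_0^{2S}r\|\nabla_xE^\tau(r)\|_{L^\infty}\,dr\le CS^{2-2a}\le\tfrac12 .
\end{equation}
The contraction principle in the norm $\sup_I|Z'|$ gives a unique solution, which is Lipschitz in $q$.

In case (i), $x+(r-s)q+Z(r)$ is the characteristic with state $(x,q+y_1)$ at time $s$, and its mean velocity between $s'$ and $s$ is $q$. The map which sends the velocity $w$ at time $s$ to this mean velocity is smooth in all the variables. We have just shown that it is bijective, with Lipschitz inverse $q\mapsto q+y_1$. Its differential is thus invertible, and the inverse function theorem gives smoothness of $y_1$, hence of $Z$. Since $J=1$ when $s=s'$, continuity gives $J>0$.

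To estimate derivatives, let $\cD$ act on $Z$ with $\pa_s+\pa_{s'}$ replaced by $\pa_s+\pa_{s'}+\pa_r$. This operator annihilates $x+(r-s)q$. The function $Z_n=\cD^nZ$ satisfies the same side conditions as $Z$; in case (ii), this is because $Z$ vanishes for $r\le\tau/32$. We claim that
\begin{equation}\label{Zn}
\sup_I\big(|Z_n|+\tau|Z_n'|\big)\le C_nL^{N_n}\tau^2/\ell=C_nL^{N_n}\delta\ell .
\end{equation}
For $n=0$ this follows from \eqref{Etau} and $|I|\le2L\tau$. For $n\ge1$ we have $Z_n''=\nabla_xE^\tau Z_n+R_n$, where $|R_n|\le CL^{N}/\ell$ by the chain rule, \eqref{Etau} and the induction hypothesis. By \eqref{contr}, $\sup_I|Z_n'|\le2\int_I|R_n|\,dr$, which proves \eqref{Zn}.

The bounds for $y_1$, $Y$ and $J$ follow at once. Since $Z''(0)=0$, the extra derivative $\pa_r$ has no effect on $y_0$. On $z_0$ it produces the term $\ell^2y_0$, which is admissible because $\ell^2\le\tau$.
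\end{proof}

For $h\in\cS$, let $\cB^\tau h$ denote the field $\cB[g]$, computed with $E^\tau$ in place of $E$, for the solution with $g(0)=h$. Let
\[
\cB^0h(s,x):=\int_{\R^3}w\,h(x-sw,w)\,dw
\]
be its analogue for free transport. If $h=\int_{\tau/2}^{2\tau}\tilde h(s',\cdot,\cdot)\,ds'$, the substitution $w=q+y_1$, made for each $s'$, gives
\begin{equation}\label{straight}
\cB^\tau h(s,x)=\iint\big(q+y_1+(1+s)E^\tau(s,x)\big)\,\tilde h(s',x-sq+z_0,q+y_0)\,J\,dq\,ds' .
\end{equation}

\subsection{Proof of Lemma \ref{lem:beam}}
After a permutation of the coordinates, we may assume that $|k_1|=\max_j|k_j|$ and $\be=e_2-(k_2/k_1)e_1$. We take $S$ so small that $S^\kappa\le\frac14$.

\medskip
\noindent$\bullet$ {\it Step 1: Definition of the beams.} Set
\[
\sigma:=\frac{\tau^{1+\kappa}}{\la\ell k\ra},\qquad V:=\frac{V_0\la\omega\ra}{\tau^3},\qquad\xi(w):=\big(\sigma(\omega+k\cdot w),\ \tau(w_2-V),\ \tau w_3\big).
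\]
Then $d\xi=\sigma|k_1|\tau^2dw$ and $|\nabla_w\xi|\le C\tau/\ell$. Solving for $w$ gives
\[
w=V\be+\frac{\xi_1/\sigma-\omega}{k_1}\,e_1+\frac{\xi_2}\tau\,\be+\frac{\xi_3}\tau\Big(e_3-\frac{k_3}{k_1}e_1\Big).
\]
Since $(\sigma|k_1|)^{-1}\le3\tau^{-2}$, it follows that
\begin{equation}\label{aff}
w/V-\be\ \mbox{ is an affine function of $\xi$ with coefficients bounded by }C\tau .
\end{equation}

We fix four functions of one variable, using the convention $\hat\chi(t)=\int e^{-itz}\chi(z)\,dz$:
\begin{itemize}
\item[--] a Schwartz function $\chi\ge0$ with $\operatorname{supp}\hat\chi\subset[-1,1]$ and $\int\hat\chi=1$;
\item[--] a real Schwartz function $\varphi$ with $\hat\varphi=1$ near $0$;
\item[--] a function $0\le\beta\in C_c^\infty(-2\pi,2\pi)$ with $\sum_{n\in\Z}\beta(\cdot+2\pi n)=1/(2\pi)$;
\item[--] a smooth $2\pi$-periodic $\varrho\ge0$ of mean value one, supported in $[\pi-1,\pi+1]$ modulo $2\pi$.
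\end{itemize}
These choices give
\begin{equation}\label{norm}
\int_\R\beta(z)\,dz=1,\qquad\int_\R\beta(z)\varrho(x_3-z)\,dz=1\quad\mbox{for all }x_3 .
\end{equation}
Define
\[
\sm(t,x_3,\xi):=\vartheta(t)\chi(\xi_1)\beta(\xi_2)\,t\beta(t\xi_3)\,\varrho(x_3),\qquad m(s',x,w):=\frac{|k_1|\tau^2}{V}\,\sm\Big(\frac{s'}\tau,x_3,\xi(w)\Big).
\]
Define $m_+$ in the same way, with $\chi$ replaced by the Schwartz function $\chi+|\varphi|*\chi$. With $Rw=(-w_1,-w_2,w_3)$, put
\[
h^{\rm bg}:=\int\big(m_+(s',x,w)+m_+(s',x,Rw)\big)\,ds',\qquad h^{\rm fr}:=\int e^{i(\omega s'+k\cdot(x+s'w))}m(s',x,w)\,ds' .
\]
The first function consists of two opposite unmodulated beams. The second is a modulation adapted to free transport.

In the \emph{low-frequency case} $\ell|k|\le\tau^{-\kappa}$, let $h=h^{\rm fr}$ and $h^\flat=0$. In the \emph{high-frequency case} $\ell|k|>\tau^{-\kappa}$, let
\[
h:=\int e^{i(\omega s'+k\cdot X(s'))}m(s',x,w)\,ds',\qquad h^\flat(x,w):=\int\varphi(z)\,h\Big(x,w-\frac{z\,e_1}{\sigma k_1}\Big)dz,
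\]
where $X$ is the characteristic of $E^\tau$ with state $(x,w)$ at time $0$. The role of $h^\flat$ is to make the error flat at $s=0$. In both cases $|h|+|h^\flat|\le h^{\rm bg}$, so
\[
g_\nu(0):=h^{\rm bg}+\re\big(c\,(h-h^\flat)\big)\ge0 .
\]
Let $g_\nu$ be the solution with this datum in the field $E^\tau$.

All the data above are supported where $|x_3-\pi|\le1$ and $|w_3|\le4\pi/\tau$. For $0\le s\le\tau/16$, the straight lines issuing from this set satisfy $|x_3-\pi|\le1+\pi/4<\pi-1$, and hence avoid $B_1$. By \eqref{Esupp}, they are characteristics of both $E$ and $E^\tau$. For $s\ge\tau/16$ the two fields coincide. Therefore $g_\nu$ solves \eqref{vl} with the original field $E$, and $\cB[g_\nu]=\cB^\tau g_\nu(0)$. Moreover, on each of these data,
\begin{equation}\label{early}
\cB^\tau=\cB^0\qquad\mbox{for }0\le s\le\tau/16 .
\end{equation}

From $g_\nu(0)\le2h^{\rm bg}$ we get
\[
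\|g_\nu(0)\|_{1,\infty}\le CV^{-1}(\tau/\sigma+|k|)\le C\la\zeta\ra/V_0 .
\]
The polynomial bounds on $g_\nu$ and $\cB[g_\nu]$ follow from the formulas for the data, Lemma \ref{lem:char}(ii), Lemma \ref{lem:tr} for $E^\tau$, and the equation. It remains to compute the force.

\medskip
\noindent$\bullet$ {\it Step 2: The force under free transport.} The function $h^{\rm bg}$ depends on $x$ only through $x_3$, and is invariant under $w\mapsto Rw$. Hence $\cB^0h^{\rm bg}$ is a function of $(s,x_3)$ times $e_3$, and
\begin{equation}\label{bg}
\PP\cB^0h^{\rm bg}=0 .
\end{equation}
Next, the substitutions $s'=s-\sigma t$ and $\xi=\xi(w)$ give
\[
\cB^0h^{\rm fr}=e^{i(\omega s+k\cdot x)}\int_\R\int_{\R^3}e^{-it\xi_1}\frac wV\,\sm\Big(\frac{s-\sigma t}\tau,x_3-\frac s\tau\xi_3,\xi\Big)d\xi\,dt .
\]
Since $w$ is affine in $\xi_1$, the inner integral is a combination of $\hat\chi(t)$ and $\hat\chi'(t)$, and vanishes for $|t|\ge1$. For $|t|\le1$, replace $w/V$ by $\be$ and $(s-\sigma t)/\tau$ by $s/\tau$. By \eqref{norm}, the resulting double integral is exactly $\vartheta(s/\tau)\be$. Using \eqref{aff} and $\sigma/\tau\le\tau^\kappa$, we obtain
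\begin{equation}\label{A2}
\cB^0h^{\rm fr}=e^{i(\omega s+k\cdot x)}\big(\vartheta(s/\tau)\be+A_2\big),\qquad|(\tau\pa_s)^j\pa_x^\alpha A_2|\le C_{j,\alpha}\tau^\kappa,
\end{equation}
where $A_2$ is supported in $\tau/4\le s\le4\tau$.

\medskip
\noindent$\bullet$ {\it Step 3: The effect of the field.} By \eqref{straight},
\[
\cB^\tau h-\cB^0h^{\rm fr}=e^{i(\omega s+k\cdot x)}A_1,\qquad A_1:=\iint e^{-i(s-s')(\omega+k\cdot q)}D\,dq\,ds',
\]
where
\[
D:=\Theta J\big(q+y_1+(1+s)E^\tau\big)\,m(s',x-sq+z_0,q+y_0)-q\,m(s',x-sq,q).
\]
In the low-frequency case $\Theta=e^{ik\cdot(z_0+s'y_0)}$. In the high-frequency case $\Theta=1$, because $X(s')=x+(s'-s)q$ along the characteristic of Lemma \ref{lem:char}(i).

By that lemma and \eqref{Etau}, we have $\Theta-1=\cO(\delta\tau^{-\kappa})$ and
\[
z_0,\quad\xi(q+y_0)-\xi(q),\quad J-1,\quad\frac{y_1+(1+s)E^\tau}{V}\quad=\ \cO(\delta).
\]
The unperturbed arguments of $\sm$ are $s'/\tau$, $x_3-sq_3$ and $\xi(q)$. Their $\cD$-derivatives of positive order are bounded by $CL\la\xi(q)\ra$, since $\ell^2\le\tau$ and $q_3=\xi_3/\tau$. Also $q/V=\cO(\la\xi(q)\ra)$ by \eqref{aff}. The function $\sm$ is fixed, smooth, and rapidly decreasing in $\xi$. The fundamental theorem of calculus and the inequality $\la\xi+\xi'\ra^{-1}\le\la\xi'\ra\la\xi\ra^{-1}$ therefore yield
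\[
D=\cO\big(\delta\tau^{-\kappa}|k_1|\tau^2\la\xi(q)\ra^{-4}\big),\qquad\mbox{so}\qquad\int_{\R^3}|\cD^nD|\,dq\le C_nL^{N_n}\frac{\delta\tau^{-\kappa}}{\sigma}.
\]

As $D$ has compact support in $s'$, a derivative $\pa_s$ of $A_1$ may be applied to the integrand as $\pa_s+\pa_{s'}$. This operator annihilates the exponential. Integrating by parts in $q$ in the direction of $k$, we find, for every $n$,
\begin{equation}\label{A1n}
|(\ell^2\pa_s)^j(\ell\pa_x)^\alpha A_1|\le CL^{N}\frac{\delta\tau^{-\kappa}}\sigma\int_{\tau/2}^{2\tau}\Big\la\frac{\ell|k|(s-s')}\tau\Big\ra^{-n}ds',
\end{equation}
with $C,N$ depending on $j,\alpha,n$. For $n=2$ the integral is at most $C\tau/\la\ell k\ra=C\sigma\tau^{-\kappa}$. The same calculation, without the exponential and without integration by parts, applies to each of the two terms of $h^{\rm bg}$. We conclude that
\begin{equation}\label{A01}
A_1=\cO(\delta\tau^{-2\kappa}),\qquad A_0:=\cB^\tau h^{\rm bg}-\cB^0h^{\rm bg}=\cO\big(\delta\tau^{-2\kappa}\la\ell k\ra\big).
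\end{equation}
By \eqref{early}, $A_0$ vanishes for $s\le\tau/16$. In the low-frequency case, so does $A_1$.

Define
\[
A_3:=(1-\eta(s/\tau))A_1-e^{-i(\omega s+k\cdot x)}\cB^\tau h^\flat .
\]
By \eqref{bg} and \eqref{A2}, we have $\PP\cB[g_\nu]=\phi_\nu+\PP\cE_\nu$ with
\begin{equation}\label{Enu}
\cE_\nu:=A_0+\re\Big(ce^{i(\omega s+k\cdot x)}\big(\eta(s/\tau)A_1+A_2+A_3\big)\Big).
\end{equation}

\medskip
\noindent$\bullet$ {\it Step 4: The term $A_3$.} We claim that, for all $n$ and $\alpha$,
\begin{equation}\label{A3}
|\pa^\alpha_{s,x}A_3|\le C_{n,\alpha}(\tau s)^n .
\end{equation}
In the low-frequency case $A_3=0$, so assume $\ell|k|>\tau^{-\kappa}$. Then $|k|$, $1/\tau$ and $1/\sigma$ are bounded by constants times fixed powers of $\ell|k|$. Call a function \emph{negligible} if each of its derivatives is $O((\ell|k|)^{-n})$ for every $n$, uniformly in $\nu$ and $V_0$.

On the support of $1-\eta(s/\tau)$ we have $L\le2$ and $|s-s'|\ge\tau/4$. So $(1-\eta(s/\tau))A_1$ is negligible by \eqref{A1n}.

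Next let $g^\flat(s,x,w)=h^\flat(x-sw,w)$. We show that
\begin{equation}\label{gflat}
\big|\pa^\alpha_{s,x,w}(e^{-i\omega s}g^\flat)\big|\le C_{n,\alpha}V^{-1}(\ell|k|)^{-n}\la\xi(w)\ra^{-5},\qquad0\le s\le2S .
\end{equation}
Each function $(\pa_s-i\omega)^jg^\flat$ solves the free transport equation, so the bounds at $s=0$ imply those at later times. It is therefore enough to take $0\le s\le\tau$, where $L\le2$. From the definitions,
\[
g^\flat=\frac{|k_1|\tau^2}Ve^{i(\omega s+k\cdot x)}\int e^{-i(s-s')(\omega+k\cdot w)}\int e^{i\Psi}\varphi(z)\,\sm\Big(\frac{s'}\tau,x_3-sw_3,\xi(w)-ze_1\Big)dz\,ds',
\]
where
\[
\Psi=-\frac{s'z}\sigma+k\cdot Y\Big(s,s',x-\frac{sz\,e_1}{\sigma k_1},w-\frac{z\,e_1}{\sigma k_1}\Big).
\]
Since $\tau^\kappa/(\sigma|k_1|)\le4\ell/\tau$, the operator $\tau^\kappa\pa_z$ acts on $Y$ as a bounded combination of the operators $\cD$. Also $\tau^\kappa s'/\sigma$ lies between $\la\ell k\ra/2$ and $2\la\ell k\ra$. For small $S$, Lemma \ref{lem:char}(ii) gives
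\[
|\tau^\kappa\pa_z\Psi|\ge\Big(\frac12-C\delta\Big)\ell|k|\ge\frac{\ell|k|}4,\qquad|(\tau^\kappa\pa_z)^j\Psi|\le C_j\ell|k|\quad(j\ge1).
\]
Apply $\pa^\alpha_{s,x,w}$ to $e^{-i\omega s}g^\flat$, again using $\pa_s+\pa_{s'}$ under the integral. This produces an amplitude which decreases rapidly in $z$ and in $\xi(w)-ze_1$. It is bounded, together with all its $\tau^\kappa\pa_z$-derivatives, by a power of $\ell|k|$ depending only on $\alpha$. Each integration by parts in $z$ now gains a factor $(\ell|k|)^{-1}$. This proves \eqref{gflat}.

Use \eqref{straight} with $\tilde h=\vartheta(s'/\tau)h^\flat/(\tau\int\vartheta)$, noting that
\[
h^\flat(x-sq+z_0,q+y_0)=g^\flat(s,x+z_0+sy_0,q+y_0).
\]
The derivatives of $z_0,y_0,y_1,J,E^\tau$ under $\pa_s+\pa_{s'}$ and $\pa_x$ are bounded by powers of $1/\tau$, and $|q|\le CV\la\xi(q)\ra$. Hence \eqref{gflat} shows that $e^{-i(\omega s+k\cdot x)}\cB^\tau h^\flat$ is negligible. Thus $A_3$ is negligible.

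Finally, since $\hat\varphi=1$ near $0$, we have $\int w_1^j(h-h^\flat)\,dw_1=0$ for all $j\ge0$. All moments of $h-h^\flat$ therefore vanish, and $\cB^0(h-h^\flat)$ is flat at $s=0$. For $s\le\tau/32$ this field equals $e^{i(\omega s+k\cdot x)}A_3$. So $A_3$ is flat at $s=0$, and Taylor's formula gives \eqref{A3}.

\medskip
\noindent$\bullet$ {\it Step 5: The norms of the error.} By \eqref{Enu}, $\cE_\nu$ is a sum of a fixed number of terms $H=e^{i(\omega_0s+k_0\cdot x)}A$. Here $\zeta_0=(\omega_0,k_0)$ is zero for $A_0$, and is $\pm\zeta$ for the other terms. Let $\tau'$ be any scale, and let $0<\lambda_0\le64\tau'$ and $0<\lambda_1\le1$. The Cauchy-Schwarz inequality and Parseval's identity give
\begin{multline}\label{bern}
\sum_{\zeta'}\big\la\big(\lambda_0(\omega'-\omega_0),\lambda_1(k'-k_0)\big)\big\ra^n|\widehat H_{\tau'}(\zeta')|\\
\le C_n\Big(\frac{\tau'}{\lambda_0\lambda_1^3}\Big)^{1/2}\max_{j+|\alpha|\le n+3}\ \sup_{\tau'/2\le s\le2\tau',\,x}|(\lambda_0\pa_s)^j(\lambda_1\pa_x)^\alpha A| .
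\end{multline}
We also have $\la(\tau')^ak'\ra\le\max\{1,\tau'/\tau\}\la\ell k_0\ra\la\ell(k'-k_0)\ra$. Set
\[
\Gamma_m(\tau'):=\sum_{\zeta'}\la(\tau')^ak'\ra\,|\zeta'-\zeta_0|^m|\widehat H_{\tau'}(\zeta')| .
\]

For $A_0$, $\eta(s/\tau)A_1$ and $A_2$, only the scales $\tau'\ge\tau/64$ contribute. For the first two, use \eqref{bern} with $(\lambda_0,\lambda_1)=(\ell^2,\ell)$, together with \eqref{A01} and the identity
\[
\delta\tau^{-2\kappa}\cdot\tau^{1/2}\ell^{-5/2}=\tau^{(5-9a)/2-2\kappa}=\tau^\kappa .
\]
This is where $a<5/9$ is needed. The extra factor $\la\ell k\ra$ in the bound for $A_0$ is affordable because that term has $k_0=0$. For $A_2$, use $(\lambda_0,\lambda_1)=(\tau,1)$ and \eqref{A2}. In all three cases,
\[
\Gamma_m(\tau')\le C_m(\tau'/\tau)^{N_m}\,\tau^\kappa\ell^{-2m}\la\ell k\ra .
\]
For $A_3$, use $(\lambda_0,\lambda_1)=(\tau',1)$ and \eqref{A3}. This gives $\Gamma_m(\tau')\le C_{m,n}(\tau\tau')^n\la\ell k\ra$ for all $\tau'$ and $n$.

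Let $M_0=N_0+1$. Summing over the dyadic scales, we obtain for every term
\begin{align*}
\sum_{\tau'}(\tau')^{-M}\Gamma_0(\tau')&\le C_M\tau^\kappa W_{M,0}(\nu)\qquad(M\ge M_0),\\
\sum_{\tau'}(\tau')^{-M_0}\Gamma_m(\tau')&\le C_mW_{M_m,0}(\nu)\qquad(m\ge1),
\end{align*}
for a suitable $M_m\ge M_0$. The first bound gives \eqref{err1}. Combining the two with
\[
\la\zeta'\ra^m\le2\la\zeta_0\ra^m+C_m|\zeta'-\zeta_0|^m
\]
gives \eqref{err2}, with $C_*$ independent of $m$. This proves Lemma \ref{lem:beam}.\qed

\subsection{Proof of Theorem \ref{thm2}}
Choose $T_0$ with $e^{T_0}-1\le\min\{S_0,\frac12\}$. Let $g^1$ be given by Proposition \ref{prop:taylor}, and let $g^2$ be given by Proposition \ref{prop:flat} with $H=\PP(G-\cB[g^1])$. Then $\PP\cB[g^1+g^2]=\PP G$ on $[0,S]$.

Let $g$ be the even part of $g^1+g^2$. Since $E$ is odd, $g$ is a nonnegative solution of \eqref{vl}, and $\cB[g]$ is the odd part of $\cB[g^1+g^2]$. Hence $\cB[g]-G$ is smooth on $[0,S]\times\T^3$, odd, and annihilated by $\PP$. It is therefore the gradient of a smooth function. The norm $\|g(s)\|_{1,\infty}$ is constant in $s$ and at most $2\eps$. Undoing \eqref{change} and using \eqref{drag}, we obtain the theorem, since $\eps$ was arbitrary.\qed

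\section{Finite-time blow-up of classical solutions}\label{sec4}

\subsection{The forced singularity}
We quote the following result.

\begin{theorem}[OpenAI \cite{OAI}; see also \cite{LR1,LR2}]\label{thm:forced}
There exist $b\in(\frac12,\frac{51}{100})$, a force $F_*\in C_c^\infty((0,\infty)\times\R^3)$, and a smooth solution $(u_*,p_*)$ of
\[
\pa_tu_*+u_*\cdot\nabla u_*-\Delta u_*+\nabla p_*=F_*,\qquad\nabla\cdot u_*=0\qquad\mbox{on }[0,1)\times\R^3,
\]
with the following properties.
\begin{itemize}
\item[(i)] The pair $(u_*,p_*)$ is supported in a fixed compact subset of $\R^3$ and vanishes for $t$ near $0$. The force is flat at $(t,x)=(1,0)$. For $t$ near $1$, $\|u_*(t)\|_{L^\infty}\ge c(1-t)^{-b}$ with $c>0$.
\item[(ii)] $\|u_*(t)\|_{L^\infty}\le C(1-t)^{-11/20}$, and for all $j,\alpha$ there are $C,N$ with $|\pa_t^j\pa_x^\alpha u_*|\le C|x|^{-N}$.
\end{itemize}
\end{theorem}

Part (i) is \cite[Theorem 1.1]{LR2}, applied to the background of \cite{LR1}; the small parameter there is $2b-1$. Compare \cite[Theorems 1.1 and 3.1]{OAI}.

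The upper bounds in (ii) are not part of the statement of \cite[Theorem 1.1]{LR2}. They are weakened forms of the estimates with which the solution is built, in \cite[Sections 5 and 9]{OAI} and \cite[Sections 1.1, 4 and 5]{LR2}, and we indicate how to read them off. Away from the origin, all derivatives of $u_*$ are bounded up to $t=1$; see \cite[Theorem 3.1(ii) and the proof of Lemma 10.2]{OAI} and \cite[Section 1]{CIV}. Near the singular point, let $(r,z)$ be cylindrical coordinates. The construction uses the scale $\lambda$ defined by $\lambda^2-z^2\lambda^{4b-2}=1-t$, so that $\lambda^2\ge1-t$ and $|z|\le\lambda^{2-2b}$. There are two regions.
\begin{itemize}
\item For $r\ge C\lambda$, the velocity is an explicit swirl $r^{-2b}H((1-t)/r^2)e_\theta$, with $H$ smooth on $[0,\infty)$.
\item For $r\le C\lambda$, it is the sum of a background of size $O(\lambda^{-2b})$, of primary pulses of size $\lambda^{-b-1/2}$ up to logarithms, and of lower-order corrections. Each space-time derivative is bounded by a power of $1/\lambda$, and the corrections are summed with cut-offs that preserve these bounds.
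\end{itemize}
Thus $|u_*|\le C\max\{r,\lambda\}^{-2b}$, and each derivative is bounded by a negative power of $\max\{r,\lambda\}$. This last quantity is at least $\sqrt{1-t}$ and at least $c|x|^2$, which gives (ii) with room to spare in the exponent.

From now on $a=11/20$, which lies in $[\frac12,\frac59)$. We extend $u_*$, $p_*$ and $F_*$ by zero to negative times. The next lemma is the usual smoothing of bounded solutions; compare \cite[Section 4]{KNSS}.

\begin{lemma}\label{lem:par}
For all $j$ and $\alpha$, $|\pa_t^j\pa_x^\alpha u_*|\le C_{j,\alpha}(1-t)^{-a(1+2j+|\alpha|)}$.
\end{lemma}
\begin{proof}
Fix $t_0\in[0,1)$ and let $l=(1-t_0)^a$. By (ii), the field $\tilde u(t,x)=l\,u_*(t_0+l^2t,lx)$ is bounded for $t\le0$, uniformly in $t_0$. With $\PP$ now denoting the Leray projection on $\R^3$, it solves
\[
\pa_t\tilde u-\Delta\tilde u=-\PP\nabla\cdot(\tilde u\otimes\tilde u)+l^3(\PP F_*)(t_0+l^2t,lx).
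\]
All derivatives of the last term are bounded uniformly in $t_0$. For $0<t\le1$, the operator $e^{t\Delta}\PP\nabla\cdot$ gains half a derivative in the H\"older-Zygmund scale, with norm at most $Ct^{-3/4}$. Repeated use of Duhamel's formula bounds all spatial derivatives of $\tilde u$ for $t\le0$. Since $\PP\nabla\cdot$ maps $C^{n+1,1/2}$ to $C^{n,1/2}$, the equation then bounds the time derivatives. Evaluating at $t=0$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Replacing $(u_*,p_*,F_*)$ by $(\sqrt\mu\,u_*,\mu p_*,\sqrt\mu\,F_*)(t,x/\sqrt\mu)$, we may assume that the viscosity in Theorem \ref{thm:forced} is $\mu$. Let $x_*=(\frac12,0,0)$ and $l=\sqrt{T/2}$, and set
\[
(U_1,P_1,F_1)(t,x):=\big(l^{-1}u_*,\,l^{-2}p_*,\,l^{-3}F_*\big)\Big(1-\frac{T-t}{l^2},\frac{x-x_*}l\Big).
\]
This is a solution of the forced Navier-Stokes equations which vanishes for $t\le T/2$. For small $T$ it is supported in $\{|x-x_*|<\frac14\}$, and we regard it as a solution on $\T^3$. Fix a smooth function $\eta_0$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
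\begin{align*}
U(t,x)&:=\eta_0(t/T)u_0(x)+U_1(t,x)-U_1(t,-x),\\
P(t,x)&:=P_1(t,x)+P_1(t,-x),\\
F&:=\pa_tU+U\cdot\nabla U-\mu\Delta U+\nabla P .
\end{align*}
The fields $U$ and $F$ are odd, $U$ is divergence free, and $U(0)=u_0$. The two copies of $U_1$ have disjoint supports, so $F(t,x)=F_1(t,x)-F_1(t,-x)$ for $t\ge T/2$. Hence $F$ is smooth up to $t=T$. By Theorem \ref{thm:forced}, {\bf (H2)} and {\bf (H3)} hold with $\Sigma=\{\pm x_*\}$.

We check that {\bf (H1)} holds with a sequence $K$ independent of $T$. With $n=1+2j+|\alpha|$, Lemma \ref{lem:par} gives
\[
|\pa_t^j\pa_x^\alpha U_1|\le C_{j,\alpha}\,l^{(2a-1)n}(T-t)^{-an}\le C_{j,\alpha}(T-t)^{-an}.
\]
The corresponding derivative of $\eta_0(t/T)u_0$ is bounded by $C_{j,\alpha}(T-t)^{-j}$, and $j\le an$. The support condition is clear.

For $T\le T_0(a,K)$, let $f$ and $\pi$ be given by Theorem \ref{thm2}. Then
\[
\pa_tU+U\cdot\nabla U-\mu\Delta U+\nabla(P+\pi)=F+\nabla\pi=\int_{\R^3}(v-U)f\,dv .
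\]
Thus $(f,U,P+\pi)$ is a classical solution of \eqref{vns} on $[0,T)$, with data $(f(0),u_0)$. It is unique by Lemma \ref{lem:uniq}. The lower bound on $\|U(t)\|_{L^\infty}$ follows from Theorem \ref{thm:forced}(i). By uniqueness, no classical solution with these data exists on $[0,T]$. The remaining assertions follow from {\bf (H2)} and Theorem \ref{thm2}.\qed

\subsection{Proof of Corollary \ref{cor}}
Extend $U$ to a smooth odd field on $[-1,1]\times\T^3$. Put $\tilde U=\eta_0(t/T)U$ and $F=\pa_t\tilde U+\tilde U\cdot\nabla\tilde U-\mu\Delta\tilde U$. Both fields vanish for $t\ge T/2$. Hence {\bf (H1)}-{\bf (H3)} hold with $a=\frac12$, $\Sigma=\{0\}$, and $K$ independent of $T$. Apply Theorem \ref{thm2} with $T=T_0$, and restrict the solution to $[0,T_0/4]$, where $\tilde U=U$.\qed

\appendix
\section{A divergence equation for flat functions}\label{app}

We use the notation of Section \ref{sec:taylor}.

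\begin{lemma}\label{lem:div}
Let $n\ge0$, and let $H\in\cA^3$ have mean zero. There are $M_\gamma\in\cA$, $|\gamma|=n+1$, such that
\begin{equation}\label{diveq}
\sum_{|\gamma|=n}\frac{n!}{\gamma!}\,\pa^\gamma M_{\gamma+e_i}=H_i,\qquad i=1,2,3 .
\end{equation}
\end{lemma}
\begin{proof}
We first show that a scalar $h\in\cA$ of mean zero is the divergence of a field in $\cA^3$ of mean zero. Near a point of $\Sigma$, taken as the origin, the field
\[
x\int_0^1t^2h(tx)\,dt
\]
has divergence $h$. It satisfies the bounds defining $\cA$, because $d^{-N}\varpi$ increases with $d$ for small $d$. Cut off these local fields, and subtract their divergences from $h$. The remainder is smooth, has mean zero, and is compactly supported in the connected open set $\Omega$. It is therefore the divergence of a field in $C_c^\infty(\Omega)$. To correct the mean of the $i$-th component, add a multiple of $\rho(x_j)e_i$ with $j\ne i$, where $\rho$ is smooth, periodic, of mean one, and zero on $[-1,1]$. This field is divergence free and vanishes near $\Sigma$.

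Iterating, we write $H_i$ as a sum of derivatives of order $3n+1$ of elements of $\cA$. Each such derivative contains some $\pa_j^{n+1}$. By linearity, it is enough to solve \eqref{diveq} for $H=e_i\,\pa_j^{n+1}h$ with $h\in\cA$. The case $n=0$ is immediate. For $n\ge1$ and $i=j$, take $M_{(n+1)e_j}=\pa_jh$. For $n\ge1$ and $i\ne j$, take
\[
M_{ne_j+e_i}=\pa_jh,\qquad M_{(n+1)e_j}=-n\,\pa_ih .
\]
In each case the other $M_\gamma$ are zero. In the last case, the $i$-th component of the left side of \eqref{diveq} is $\pa_j^{n+1}h$, the $j$-th is $n\pa_j^n\pa_ih-n\pa_j^n\pa_ih=0$, and the remaining one vanishes.
\end{proof}

\end{document}
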